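\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\tX}{\widetilde X}
\newcommand{\hG}{\widehat G}
\newcommand{\cD}{\mathcal D}
\newcommand{\cI}{\mathcal I}
\newcommand{\ep}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Prob}{Prob}

\begin{document}

\title{\'Swi\c{a}tkowski's cubical model and the measure equivalence rigidity
of pure braid groups on graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a graph without cut points, together with the universal cover of
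\'Swi\c{a}tkowski's model for its configuration space, can be rebuilt from the
pattern of products of free groups inside its braid group, once there are enough
particles. We deduce that these braid groups, pure or not, are superrigid for measure
equivalence: a countable group is measure equivalent to one of them only if the two
agree up to finite index and finite kernel. In particular, the measure equivalence
class determines the graph and the number of particles, and all free ergodic
probability measure preserving actions are $W^*$-superrigid up to virtual conjugacy.
The hypothesis on cut points cannot be dropped.
\end{abstract}

{\small {\it 2020 Mathematics Subject Classification}: Primary: 20F36, 37A20, 55R80;
Secondary: 20F65, 20F67, 46L36.

{\it Keywords and phrases}: Configuration space on a graph, pure graph braid group,
\'Swi\c{a}tkowski complex, measure equivalence, superrigidity.}

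\section{Introduction}

Aguilar-Guzm\'an, Gonz\'alez and Hoekstra-Mendoza \cite{AGH} described the generators of
the pure braid group of a tree, and the equivariant homotopy type of the ordered
configuration space when there are at most three particles. They also proved that, with
one exception, the higher topological complexities of these spaces depend only on the
number $n$ of particles and the number $m$ of essential vertices. For a general graph
with $m\ge2$ and $n\geq2m$, Knudsen \cite{Knu} showed that they depend only on $m$, as
Farber \cite{Far} had conjectured. Such invariants therefore keep very little of the
graph. Configuration spaces on a graph $\Gamma$ are aspherical, so their whole homotopy
theory lies in the braid group $B_n\Gamma$ and the pure braid group $P_n\Gamma$, and one
wants to know how much these groups remember. We show that, for graphs without cut points
and with enough particles, they remember everything, even when they are only known up to
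measure equivalence. This is Gromov's very weak notion of sameness, under which all
infinite amenable groups are equivalent, as are all lattices in a given Lie group.

Let $\Gamma$ have no cut points, $m\geq2$ essential vertices and $|E|$ edges (bivalent
vertices being suppressed), and let $n\geq 2|E|+m+2$. Let $\hG$ be the natural extension
of $B_n\Gamma$ by the finite group $\Aut(\Gamma)$. Our main result,
Theorem~\ref{superrigid}, says that \emph{every countable group which is measure
equivalent to $P_n\Gamma$ maps to $\hG$ with finite kernel and with image of finite
index}. It rests on Theorem~\ref{couplings}, which says that every measure equivalence
between two such braid groups comes from an isomorphism of the graphs, and forces the
numbers of particles to agree. As an application, a free ergodic action of $P_n\Gamma$ or
$B_n\Gamma$ can be recovered, group included and up to virtual conjugacy, from its orbit
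relation or from its von Neumann algebra (Corollary~\ref{actions}).

Earlier rigidity results for graph braid groups concern finer equivalence relations or few
particles. Sabalka \cite{Sab} recovered a tree from the isomorphism type of its braid
group on four or five strands. Oh \cite{Oh} and An--Oh \cite{AO1,AO2} used the
intersection pattern of product subcomplexes to study quasi-isometries of $2$-braid groups
and of tree $4$-braid groups. Subgroups carried by subgraphs, and products of them, are
studied in \cite{Gen,JS,AOP}. On the other side, superrigidity for measure equivalence
was discovered by Kida \cite{Kid1} for mapping class groups, following Furman's work on
higher rank lattices \cite{Fur1}. It is also known, for instance, for
$\operatorname{Out}(F_N)$, $N\geq3$ \cite{GH}, and for many Higman groups \cite{HH2}. It
fails for right-angled Artin groups \cite{HH1}. Graph braid groups embed in right-angled
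Artin groups \cite{CW} and act freely and cocompactly on CAT(0) cube complexes. We know of
no earlier infinite superrigid group with either property.

The plan of the proof is Kida's: attach a combinatorial object to the group, show that
its symmetries are the obvious ones, as Ivanov \cite{Iva} did for the curve complex, and
show that measure equivalences preserve it. Our object, introduced in Section~3, is a
poset of subtrees, each swept out by a few particles moving around one vertex of
$\Gamma$. It is related to the intersection complexes of \cite{Oh}. In Section~4 we
rebuild the cubical model from this poset. In Section~5 we prove that the poset is
preserved, by a counting argument on actions on trees in the tradition of Adams
\cite{Ada} and Monod--Shalom \cite{MS}.

Both hypotheses are needed in some form. Theorem~\ref{couplings} fails for graphs with
cut points, and superrigidity fails for every tree with an essential vertex
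(Proposition~\ref{cutpoints}). Some lower bound on $n$ is necessary too, but we do not
claim that ours is optimal.

\section{Preliminaries}

\subsection{Measure equivalence}

\begin{definition}
A \emph{coupling} of countable groups $G$ and $G'$ is a nonzero standard measure space
$(\Sigma,\mu)$ with a measure preserving action of $G\times G'$ such that each factor acts
freely, with a measurable fundamental domain of finite measure. The groups are
\emph{measure equivalent} if they admit a coupling.
\end{definition}

Null sets are discarded without comment. A group is measure equivalent to its subgroups of
finite index and to its quotients by finite normal subgroups. Two free ergodic probability
measure preserving actions $G\curvearrowright Z$ and $G'\curvearrowright Z'$ are
\emph{stably orbit equivalent} if their orbit relations have isomorphic restrictions to
sets of positive measure. In that case there is an ergodic coupling with
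$\Sigma/G'\cong Z$ and $\Sigma/G\cong Z'$ \cite{Fur2}. The actions are \emph{virtually
conjugate} if they are induced from actions of subgroups of finite index which become
conjugate after dividing by finite normal subgroups.

The following criterion goes back to \cite{Fur1,MS}; see \cite[Section~3]{Kid2} and
\cite[Section~2]{BFS} for general forms.

\begin{theorem}\label{criterion}
Let $G$ have finite index in a countable group $\hG$ in which every nontrivial element has
infinitely many $G$-conjugates. Assume that each coupling $\Sigma$ of $G$ with itself
admits a measurable map $\kappa\colon\Sigma\to\hG$ with
$\kappa((g,g')\omega)=g'\kappa(\omega)g^{-1}$. Then, for each coupling $\Sigma$ of $G$ with
a countable group $\Lambda$, there are a homomorphism $\rho\colon\Lambda\to\hG$ with finite
kernel and image of finite index, and a measurable map $\kappa\colon\Sigma\to\hG$ with
$\kappa((g,\lambda)\omega)=\rho(\lambda)\kappa(\omega)g^{-1}$.
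\end{theorem}

\subsection{\'Swi\c{a}tkowski's model}

Graphs are finite and connected, have no bivalent vertices, and have at least one
essential vertex (a vertex of degree at least $3$). Multiple edges are allowed. Let $V$ be
the set of essential vertices of $\Gamma$, put $m=|V|$, and let $E$ be the set of edges.
Let $H(v)$ be the set of the $d(v)$ half-edges at $v\in V$, put $H=\bigsqcup_vH(v)$, and
let $e(h)$ be the edge containing $h$. The groups $P_n\Gamma\leq B_n\Gamma$ are the
fundamental groups of the ordered and unordered configuration spaces of $n$ points on
$\Gamma$. The index is $n!$.

\begin{definition}
A \emph{state} is a function $p\colon V\sqcup E\to\mathbb N$ with total sum $n$ and with
$p(v)\leq1$ for $v\in V$. We call $v$ \emph{occupied} if $p(v)=1$ and \emph{empty}
otherwise. Let $h\in H(v)$. If $v$ is occupied, the \emph{push} along $h$ moves a particle
from $v$ to $e(h)$. If $v$ is empty and $p(e(h))\geq1$, the \emph{pull} along $h$ is the
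reverse move. Both moves have \emph{label} $h$ and \emph{colour} $v$. The cube complex
$X=X_n\Gamma$ has the states as vertices and the moves as edges. A family of moves at $p$
spans a cube when their colours are distinct and, for each $e\in E$, at most $p(e)$ of them
pull from $e$.
\end{definition}

\begin{theorem}[\cite{Swi}]
The complex $X$ is nonpositively curved and is homotopy equivalent to the unordered
configuration space of $n$ points on $\Gamma$.
\end{theorem}

Thus the torsion-free group $G=B_n\Gamma$ acts freely and cocompactly on the CAT(0) cube
complex $\tX$. For a vertex $p$ of $\tX$ we write $p(v)$ and $p(e)$ for the values of its
state. The edges at a vertex of $\tX$ have distinct labels, and a push spans a square with
every move of another colour.

\begin{definition}
The pair $(\Gamma,n)$ is \emph{stable} if the space $\Gamma$ has no cut point and
$n\geq2|E|+m+2$.
\end{definition}

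For such a graph there are no loops or leaves, $m\geq2$, and $\Gamma-v$ is connected for
all $v$. Primes will refer to a second pair $(\Gamma',n')$. When $n=n'$, an isomorphism
$\Gamma\to\Gamma'$ (a bijection of half-edges respecting vertices and edges) induces an
isomorphism $X\to X'$. Let $\cI(\tX,\tX')$ be the countable set of all lifts
$\tX\to\tX'$ of such maps. The group $\hG=\cI(\tX,\tX)$ fits in an exact sequence
\[
1\longrightarrow B_n\Gamma\longrightarrow\hG\longrightarrow\Aut(\Gamma)\longrightarrow1 .
\]

\subsection{CAT(0) cube complexes}

We use the following standard facts on a finite-dimensional CAT(0) cube complex (see
\cite{CS}). The graph distance between two vertices counts the hyperplanes separating
them, and any three vertices have a median. Finitely many pairwise intersecting convex
subcomplexes have a common vertex (Helly's property). Collapsing all edges dual to a family
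of hyperplanes gives a CAT(0) cube complex, whose hyperplanes are the remaining ones. A
group of automorphisms with a bounded orbit preserves a cube.

\section{Domains in \'Swi\c{a}tkowski's model}

From now on $(\Gamma,n)$ is stable, unless we say otherwise. Hyperplanes of $\tX$ have
labels, and two of the same colour never cross. So collapsing all edges of colour other
than $v$ gives a tree $T_v$, on which $G$ acts preserving labels. Write $p_v$ for the image
in $T_v$ of a vertex $p$ of $\tX$, and put $p^v=(p_u)_{u\neq v}$. The map $p\mapsto(p_v)$
is an isometric embedding of the vertices of $\tX$ in $\prod_vT_v$ with the sum metric, and
we treat it as an inclusion. For subtrees $\tau_v\subseteq T_v$, the notation
$\prod\tau_v\subseteq\tX$ means that every tuple of vertices occurs. The stabilizer in $G$
of a vertex of $\prod T_v$ has bounded orbits in $\tX$, so it is trivial.

Each edge of $T_v$ joins an occupied vertex to an empty one. Since pushes commute with moves
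of other colours, an occupied vertex $x$ lies on exactly one edge with each label
$h\in H(v)$. Let $\st(x)$ be the union of these edges. Let $\ep_h$ denote the unit vectors
of $\mathbb Z^{H(v)}$, let $\one$ be their sum, and let $|a|$ be the sum of the entries of
$a$. The \emph{flux} $c=(c_h)$ is the function on the vertices of $T_v$, with values in
$\mathbb Z^{H(v)}$ and defined up to a constant, which increases by $\ep_h$ along a push
with label $h$. If an edge $e$ has halves $h\in H(u)$ and $k\in H(v)$, then
\begin{equation}\label{flux}
p(e)-c_h(p_u)-c_k(p_v)\quad\text{does not depend on the vertex $p$ of $\tX$.}
\end{equation}

For $j\geq0$, let $Y_j=Y_j(v)$ be the connected graph whose empty and occupied vertices
are the vectors $a\in\mathbb N^{H(v)}$ with $|a|=j$ and $|a|=j-1$ respectively, an occupied
vertex $a$ being joined to $a+\ep_h$ by an edge labelled $h$. It is the model for $j$
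particles on the star of $v$. For $j\geq2$, removing the leaves $j\ep_h$ gives a graph
without leaves which contains all occupied vertices. The group $\pi_1Y_j$ is trivial for
$j\leq1$, nontrivial for $j=2$, and nonabelian for $j\geq3$.

\begin{definition}
Let $p$ be a vertex of $\tX$, let $a\in\mathbb N^{H(v)}$ satisfy $a_h\leq p(e(h))$ for all
$h$, and put $j=|a|+p(v)$. Freeze all particles except the one at $v$, if any, and $a_h$ of
those on each $e(h)$. The moves of colour $v$ by the remaining particles trace out a copy
of $Y_j$ in $X$. The component through $p$ of its preimage in $\tX$ is a \emph{local tree}.
Its image $D=D(p,v,a)$ in $T_v$ is a \emph{domain} of \emph{colour} $v$ and
\emph{level} $j$.
\end{definition}

Edges at a vertex of a local tree have distinct labels, so its projection to $T_v$ is
locally injective, hence injective. The local tree is therefore $D\times p^v$, and $D$ is
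the universal cover of $Y_j$. The covering map $c_D\colon D\to Y_j$ is the flux, normalized
so that each coordinate has minimum $0$ on $D$. In particular $c_D$ and $j$ depend only on
the subtree $D$, and $c_D(p_v)=a$. A domain of positive level is the union of the stars of
its occupied vertices.

\begin{lemma}[Subdomains]\label{sub}
Let $D$ have level $j$. For $r\in\mathbb N^{H(v)}$ with $|r|\leq j$, let
$Y(r)\cong Y_{j-|r|}$ be the subgraph of $Y_j$ spanned by the vertices $a\geq r$. The
domains contained in $D$ are the components of the sets $c_D^{-1}Y(r)$, and have level
$j-|r|$. If components over $Y(r)$ and $Y(r')$ meet, their intersection is a component over
$Y(\max(r,r'))$.
\end{lemma}

\begin{proof}
If $D\times p^v$ is a local tree, the component over $Y(r)$ through $x$ is
$D((x,p^v),v,c_D(x)-r)$. Conversely, let $D_1\subseteq D$ be a domain. Then
$r=c_D-c_{D_1}$ is a constant vector with $r\geq0$, and $D_1$ is a connected cover of
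$Y(r)$, so it is a component. The last assertion holds because an intersection of subtrees
is connected.
\end{proof}

In particular, a proper subdomain has smaller level.

\begin{lemma}[Products]\label{product}
Let $p$ be a vertex of $\tX$. Call a family of vectors $a^v=(a_h)_{h\in H(v)}\geq0$,
$v\in V$, \emph{available} at $p$ if $a_h+a_k\leq p(e)$ for each edge $e$ with halves $h$
and $k$.
\begin{enumerate}
\item If $(a^v)$ is available at $p$, then $\prod_vD(p,v,a^v)\subseteq\tX$.
\item Let $\tau_v\ni p_v$ be subtrees with $\prod\tau_v\subseteq\tX$, and put
$a_h=c_h(p_v)-\min_{\tau_v}c_h$ for $h\in H(v)$. Then $(a^v)$ is available at $p$ and
$\tau_v\subseteq D(p,v,a^v)$, with equality if $\tau_v$ is a domain.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1) the vertices are given disjoint sets of particles. This defines a label-preserving
cubical map $\prod_vY_{j_v}(v)\to X$, which we lift to universal covers. In (2), the
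inequalities follow from \eqref{flux}, since the coordinates vary independently and
$q(e)\geq0$ for every vertex $q$. By the choice of $a^v$, paths in $\tau_v\times p^v$ use
no frozen particle, which gives the inclusion. If $\tau_v$ is a domain, then both sides
have the same level, so they are equal.
\end{proof}

\begin{lemma}[Transport]\label{transport}
\begin{enumerate}
\item Suppose $p$ and $q$ are joined by moves of colours other than $v$, through vertices
$r$ with $r(e(h))\geq a_h$ for all $h\in H(v)$. Then $D(p,v,a)=D(q,v,a)$, and the two local
trees have the same stabilizer in $G$. By such moves, the frozen particles can be brought
to any prescribed positions other than $v$.
\item Suppose $p_v=q_v=x$ lies in a subtree $\tau\subseteq T_v$, with $\tau\times p^v$ and
$\tau\times q^v$ contained in $\tX$. Then (1) applies with $a_h=c_h(x)-\min_\tau c_h$.
\end{enumerate}
\end{lemma}

\begin{proof}
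For (1) we may assume that $q$ is obtained from $p$ by one push, with label $k\in H(u)$.
Put $D=D(p,v,a)$. Apply Lemma~\ref{product}.1 with $a^v=a$ and the other vectors zero. As
$D(p,u,0)=\st(p_u)$, we get $D\times q^v\subseteq\tX$, so $D=D(q,v,a)$ by
Lemma~\ref{product}.2. Each of the two local trees is obtained from the other by following
the edges labelled $k$, so they have the same stabilizer. The last sentence of (1) holds
because $\Gamma-v$ is connected: push all frozen particles onto edges, carry them one at a
time across vertices other than $v$, and finally pull at the prescribed vertices.

For (2), let $r$ lie on a geodesic from $p$ to $q$, so that $r_v=x$. For a vertex $t$ of
$\tau$, the median of $(t,p^v)$, $(t,q^v)$ and $r$ is $(t,r^v)$. Hence
$\tau\times r^v\subseteq\tX$, and $r(e(h))\geq a_h$ by Lemma~\ref{product}.2.
\end{proof}

Taking $\tau=D$, we see that all local trees over a domain $D$ have the same stabilizer. We
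denote it by $A_D$. It is the deck group of $D\to Y_j$, so it is free. If $D$ has colour
$v$, a nontrivial element of $A_D$ fixes a vertex of $T_u$ for each $u\neq v$, and acts on
$T_v$ hyperbolically with axis in $D$. By Lemma~\ref{sub}, $D_1\subseteq D_2$ implies
$A_{D_1}\leq A_{D_2}$.

\begin{lemma}\label{groups}
Let $D_1$ and $D_2$ be domains.
\begin{enumerate}
\item If $A_{D_1}\cap A_{D_2}\neq1$, then $D_1$ and $D_2$ have the same colour,
$D_1\cap D_2$ is a domain, and $A_{D_1}\cap A_{D_2}=A_{D_1\cap D_2}$.
\item If $D_1$ has level at least $2$ and $A_{D_1}\cap A_{D_2}$ has finite index in
$A_{D_1}$, then $D_1\subseteq D_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A common nontrivial element determines the colour $v$, and its axis lies in
$\tau=D_1\cap D_2$. Choose local trees $D_1\times p^v$ and $D_2\times q^v$ with
$p_v=q_v\in\tau$. By Lemmas~\ref{transport}.2 and~\ref{product}.2,
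$\tau\subseteq D(p,v,a)=D(q,v,a)\subseteq D_1\cap D_2$. So $\tau$ is a domain. An element
of $A_{D_1}\cap A_{D_2}$ preserves $\tau$ and fixes $p^v$, so it lies in $A_\tau$. The
other inclusion is clear.

(2) Each occupied vertex of $D_1$ lies on the axis of an element of $A_{D_1}$, hence on the
axis of a power lying in $A_{D_2}$. So $D_2$ contains this vertex and its star.
\end{proof}

The next lemma recognizes subgroups of the groups $A_D$ from their actions on the trees.

\begin{lemma}\label{recognition}
\begin{enumerate}
\item A subgroup $L\leq G$ which fixes a vertex of $T_u$ for each $u\neq v$ lies in $A_D$
for some domain $D$ of colour $v$.
\item For each $v\in V$, let $D_v$ be a domain of colour $v$ and let
$1\neq L_v\leq A_{D_v}$. If each $L_v$ preserves each $D_u$, then there are domains $D_v^*$
with $\prod D_v^*\subseteq\tX$ and $L_v\leq A_{D_v^*}$.
\end{enumerate}
\end{lemma}

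\begin{proof}
(1) Collapse the edges of colour $v$. The resulting CAT(0) cube complex has the tuples $p^v$
as vertices, and $L$ has bounded orbits in it. So $L$ preserves a cube. It preserves colours
and distinguishes pushes from pulls, so it fixes a vertex $p^v$. The fibre over $p^v$ is the
local tree with $a_h=p(e(h))$.

(2) Let $u\neq v$. An element of $L_v$ fixes a vertex of $T_u$ and preserves $D_u$, so it
fixes a vertex of $D_u$. Edges at a vertex of $D_u$ have distinct labels, so it fixes $D_u$
pointwise. Let $\tau_v\subseteq D_v$ be the minimal $L_v$-invariant subtree of $T_v$, that
is, the union of the axes. An edge of $D_u$ is a hyperplane of $\tX$ preserved by $L_v$. The
two sides of its carrier have the same image in $T_v$. This image is an $L_v$-invariant
subtree, so it contains $\tau_v$. Hence, for all vertices $x\in D_u$ and $y\in\tau_v$, there
is a vertex $p$ with $p_u=x$ and $p_v=y$.

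Given $(x_v)\in\prod\tau_v$, the convex sets $\{p:p_v=x_v\}$ thus meet pairwise. Helly's
property gives $\prod\tau_v\subseteq\tX$. Fix $p$ in this product. Lemma~\ref{product} gives
domains $D_v^*\supseteq\tau_v$ with $\prod D_v^*\subseteq\tX$. For $g\in L_v$, the vertex
$gp=(gp_v,p^v)$ lies in the local tree $D_v^*\times p^v$. So $g$ preserves this local tree.
\end{proof}

\begin{definition}
A \emph{frame} is a set $\{D_v\}_{v\in V}$ of domains, one of each colour, such that
$\prod D_v\subseteq\tX$ and every $A_{D_v}$ is nonabelian. Let $\cD_0$ be the set of all
members of frames. Let $\cD$ be the union of $\cD_0$ with the set of domains of level $2$,
ordered by inclusion.
\end{definition}

In a frame, $A_{D_v}$ fixes $q^v$ for every $q\in\prod D_u$, so it fixes the other members
pointwise. Hence the groups $A_{D_v}$ commute with each other. By Lemma~\ref{product}.2, the
levels in a frame add up to at most $n$. We call the frame \emph{full} if the sum is $n$.

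\begin{lemma}\label{poset}
\begin{enumerate}
\item Each member of $\cD_0$ belongs to a full frame.
\item $\cD_0$ contains all domains of level $j$ with $3\leq j\leq1+\max_vd(v)$.
\item Each domain of level $2$ is the intersection of two domains of level $3$.
\item $\cD$ contains all subdomains of level at least $2$ of its members. The height of a
member of level $j$ in this poset is $j-2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Write the frame as $\{D(p,u,a^u)\}$. Every edge has an end other than $v$, so all unused
particles can be added to the vectors $a^u$ with $u\neq v$.

(2) We have $2|E|\geq\max d(v)+3(m-1)$, so there are at least $3(m-1)$ frozen particles.
Using Lemma~\ref{transport}.1, bring three of them next to each vertex $u\neq v$, and apply
Lemma~\ref{product}.1.

(3) Write the domain as $D(p,v,a)$, with frozen particles on two edges $e(h)\neq e(k)$ at
$v$. By Lemma~\ref{sub} it equals $D(p,v,a+\ep_h)\cap D(p,v,a+\ep_k)$.

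(4) A member of a frame may be replaced by any subdomain of level at least $3$. The
assertion on heights follows from Lemma~\ref{sub}.
\end{proof}

\section{Combinatorics in the poset of domains}

Let $(\Gamma,n)$ and $(\Gamma',n')$ be stable. By an \emph{isomorphism}
$\Phi\colon\cD\to\cD'$ we mean an isomorphism of posets such that $\Phi$ and $\Phi^{-1}$ take
frames to frames. It preserves levels, by Lemma~\ref{poset}.4. Each element of
$\cI(\tX,\tX')$ induces an isomorphism. The goal of this section is to go in the opposite
direction.

\begin{theorem}\label{rebuild}
If an isomorphism $\cD\to\cD'$ exists, then $n=n'$ and $\Gamma\cong\Gamma'$. Moreover, one
can attach to each isomorphism $\Phi$ an element $g_\Phi\in\cI(\tX,\tX')$, depending only on
the values of $\Phi$ on a fixed finite set, so that $g_{\mathrm{id}}=1$ and
$g_{g'\Phi g^{-1}}=g'g_\Phi g^{-1}$ for all $g\in\hG$ and $g'\in\hG'$.
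\end{theorem}

The idea is to recognize a particle sitting at a vertex $v$ from the domains of level $2$ in
which it takes part.

\subsection{Fans}

If $x$ is an occupied vertex of a domain $b$ of level $2$, then $c_b(x)=\ep_h$ for a unique
$h$. We call $h$ the \emph{direction} of $b$ at $x$.

\begin{definition}
A \emph{fan} in $D\in\cD$ is a set of at least three subdomains of level $2$ such that any
two of them, but no three, lie in a common subdomain of $D$ of level $3$.
\end{definition}

An isomorphism takes fans to fans. Suppose $v$ is occupied at $p$, and let
$S\subseteq H(v)$ consist of at least three half-edges $h$ with $p(e(h))\geq1$. Then
\begin{equation}\label{standardfan}
\{D(p,v,\ep_h)\}_{h\in S}\quad\text{is a fan in}\quad
D\bigl(p,v,\textstyle\sum_{h\in S}\ep_h\bigr).
\end{equation}
Indeed, the larger domain lies in $\cD$ by Lemma~\ref{poset}.2, and two members lie in
$D(p,v,\ep_h+\ep_k)$. If a domain $t$ of level $3$ contains the member indexed by $h$, then
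$c_t(p_v)\geq\ep_h$. Since $|c_t(p_v)|=2$, it contains at most two members.

\begin{lemma}[Centres of fans]\label{fan}
For each fan there is an occupied vertex $x$, its \emph{centre}, such that any two members
intersect in $\st(x)$. The members have distinct directions at $x$.
\end{lemma}

\begin{proof}
It suffices to treat a fan $\{b_1,b_2,b_3\}$, say in a domain $D$ of level $j$. Choose
subdomains $t_{il}\supseteq b_i\cup b_l$ of level $3$. They are distinct, so
$t_{12}\cap t_{13}$ is a proper subdomain of $t_{12}$ containing $b_1$, and therefore equals
$b_1$. The same holds for the other two pairs. By Helly's property the $t_{il}$ have a common
vertex $y$, which then lies in every $b_i$.

Let $b_i$ be the component over $Y(r_i)$ through $y$. The $r_i$ are distinct and
$|r_i|=j-2$. Any two of them dominate a common vector of sum $j-3$, so they differ by moving
one unit from one entry to another. Hence there are distinct $h_1,h_2,h_3$ such that either
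$r_i=s+\ep_{h_i}$ for all $i$, or $r_i=z-\ep_{h_i}$ for all $i$. In the first case the
component over $Y(s)$ through $y$ has level $3$ and contains every $b_i$, which is excluded.
In the second case each $b_i\cap b_l$ is the component over $Y(z)$ through $y$. This has
level $1$, so it is the star of an occupied vertex $x$ with $c_D(x)=z$. Finally
$c_{b_i}(x)=z-r_i=\ep_{h_i}$.
\end{proof}

Let $\Omega$ be the set of vertices $p$ of $\tX$ with $p(v)=1$ for all $v\in V$ and
$p(e)\geq2$ for all $e\in E$. For $p\in\Omega$ and $h\in H(v)$, put
\[
b_h(p)=D(p,v,\ep_h),\qquad D_v(p)=D(p,v,\one).
\]
The $D_v(p)$ form a frame, and $\{b_h(p)\}_{h\in H(v)}$ is a fan in $D_v(p)$ with centre
$p_v$.

\begin{lemma}\label{psi}
Let $\Phi\colon\cD\to\cD'$ be an isomorphism. For each $p\in\Omega$ there are a unique
$\Psi(p)\in\Omega'$ and a unique bijection $\theta_p\colon H\to H'$ with
\begin{equation}\label{defpsi}
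\Phi(b_h(p))=b_{\theta_ph}(\Psi(p))\qquad\text{for all }h\in H.
\end{equation}
The map $\theta_p$ takes each set $H(v)$ onto a set $H(v')$, and
$\Psi\colon\Omega\to\Omega'$ is a bijection.
\end{lemma}

\begin{proof}
The domains $\Phi D_v(p)$ form a frame, so their colours $v'$ run once through $V'$. Let
$x'_{v'}$ be the centre of the fan $\{\Phi b_h(p)\}_{h\in H(v)}$, and let
$\theta_ph\in H(v')$ be the direction of $\Phi b_h(p)$ at this centre. Then $\theta_p$ is
injective, so $|H|\leq|H'|$. By symmetry $|H|=|H'|$, so $\theta_p$ maps each $H(v)$ onto
$H(v')$.

The tuple $p'=(x'_{v'})$ lies in the product of a frame, so it is a vertex of $\tX'$. The
domain $D'=\Phi D_v(p)$ has level $d(v)+1$ and contains subdomains with every direction at
$x'_{v'}$. Hence $c_{D'}(x'_{v'})=\one$. Lemma~\ref{product}.2 now gives $p'\in\Omega'$ and
$D'=D_{v'}(p')$. By Lemma~\ref{sub}, $D'$ has only one subdomain of level $2$ with a given
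direction at $x'_{v'}$. So \eqref{defpsi} holds with $\Psi(p)=p'$. Uniqueness is clear from
Lemma~\ref{fan}, and the same construction applied to $\Phi^{-1}$ gives the inverse of
$\Psi$.
\end{proof}

\subsection{Steps}

Let $p\in\Omega$, and let $h\neq k$ in $H(v)$ satisfy $p(e(k))\geq3$. The \emph{step}
$(h,k)$ pushes along $h$ and then pulls along $k$. It ends at a vertex $p\cdot(h,k)$ of
$\Omega$, and the step $(k,h)$ undoes it.

\begin{lemma}\label{steps}
If $q=p\cdot(h,k)$, then $\theta_q=\theta_p$ and
$\Psi(q)=\Psi(p)\cdot(\theta_ph,\theta_pk)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{transport}.1, $b_l(p)=b_l(q)$ for $l\notin H(v)$. So $\theta_p=\theta_q$ off
$H(v)$, both maps take $H(v)$ onto the same set $H(v')$, and $\Psi(p)$ and $\Psi(q)$ agree
in all coordinates but $v'$. Their remaining coordinates $x_p$ and $x_q$ are distinct,
because $\Psi$ is injective.

Let $y$ be the vertex between $p$ and $q$. Then $b_k(p)=D(y,v,\ep_h+\ep_k)=b_h(q)$. Call
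this domain $b$. Take any $l\in H(v)\setminus\{h,k\}$, and let $z$ be obtained from $y$ by
pulling along $l$. Then
\[
b_l(p)=D(y,v,\ep_h+\ep_l)=D(z,v,\ep_h),\qquad
b_l(q)=D(y,v,\ep_k+\ep_l)=D(z,v,\ep_k).
\]
Since $z(e(l))\geq1$, these two domains belong to a fan, by \eqref{standardfan} with
$S=\{h,k,l\}$. Lemma~\ref{fan} gives an occupied vertex $x_l$ with
\[
\Phi b\cap\Phi b_l(p)=\st(x_p),\qquad
\Phi b\cap\Phi b_l(q)=\st(x_q),\qquad
\Phi b_l(p)\cap\Phi b_l(q)=\st(x_l).
\]
A star has only one occupied vertex. So $x_l=x_p$ would put $x_p$ in $\st(x_q)$, which is
impossible; similarly $x_l\neq x_q$. By Helly's property the three stars have a common
vertex. It must be an empty vertex $y'$ adjacent to $x_p$, $x_q$ and $x_l$. Let $h'$, $k'$
and $l'$ be the labels of these three edges. Any two of the edges lie in a common domain, so
the labels are distinct. Thus $\Psi(q)=\Psi(p)\cdot(h',k')$.

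Suppose a domain of level $2$ contains two edges at $y'$, with labels $l_1\neq l_2$. Its
normalized flux at $y'$ is then $\ep_{l_1}+\ep_{l_2}$. So its direction at the far end of
each of the two edges is the label of the other one. Applied to $\Phi b$, this gives
$\theta_pk=k'$ and $\theta_qh=h'$. Applied to $\Phi b_l(p)$ and $\Phi b_l(q)$, it gives
$\theta_pl=l'=\theta_ql$. Hence $\theta_p=\theta_q$ off $\{h,k\}$, so both maps send
$\{h,k\}$ onto the same pair, which is $\{h',k'\}$. It follows that $\theta_ph=h'$ and
$\theta_qk=k'$.
\end{proof}

It remains to show that steps connect $\Omega$. The following lemma is the reason why cut
points have to be excluded.

\begin{lemma}\label{surjective}
Let $\Gamma$ have no cut point, let $e\in E$, and let $N\geq3$. The vertices $p$ with
$p(e)\geq1$ span a connected subcomplex $K$ of the universal cover of $X_N\Gamma$.
\end{lemma}

\begin{proof}
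Let $s$ and $t$ be the ends of $e$. A $2$-connected graph has an $st$-numbering \cite{LEC}.
This is a linear order on $V$, with $s$ first and $t$ last, in which every other vertex has a
lower and a higher neighbour. Extend it to a linear order on the set $V\sqcup(E-\{e\})$ of
\emph{positions}, placing each edge between its ends.

Let $p\notin K$. A \emph{descent} from a position $z$ is an edge path starting at $p$ in
which one particle, initially at $z$, passes through decreasing positions to $s$ and is then
pushed onto $e$. \emph{Ascents}, through $t$, are defined in the same way. A lowest particle
always has a descent, and a highest one always has an ascent.

Consider a descent from $z$ and an ascent by a different particle from $z'\geq z$. They use
disjoint sets of colours. They pull from the same edge only if $z=z'$, and that edge then
holds two particles. So the two paths span a rectangle of squares, whose two far sides lie
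in $K$. Hence they end in the same component of $K$. It follows that there is a component
$\chi(p)$ of $K$ which contains the end of every descent from a position $z$ such that another
particle is at a position $\geq z$. It also contains the end of every ascent satisfying the
symmetric condition. For $p\in K$, let $\chi(p)$ be the component containing $p$.

It suffices to show that $\chi(p)=\chi(q)$ whenever $q$ is obtained from $p$ by a push, say
of colour $u$. This is clear if $p\in K$. If $p\notin K$ and $q\in K$, the push is itself a
descent from $s$ or an ascent from $t$, and we are done. Suppose $p,q\notin K$. There are at
least two particles other than the one being pushed, and none of them is at $u$. By symmetry
we may assume that the lowest of them is at a position $z<u$. It has a descent using only
colours lower than $u$, and this descent is possible both at $p$ and at $q$. The push commutes
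with it, so the two descents end at adjacent vertices of $K$. A third particle is at a
position $\geq z$, so these ends lie in $\chi(p)$ and $\chi(q)$ respectively.
\end{proof}

\begin{proposition}\label{connected}
Any two vertices of $\Omega$ are joined by a sequence of steps.
\end{proposition}

\begin{proof}
For $r\in\mathbb N^E$, let $X(r)\cong X_{n-|r|}\Gamma$ be the subcomplex of $X$ spanned by the
states with $p(e)\geq r_e$ for all $e$. By Lemma~\ref{surjective}, raising one entry of $r$ by
one gives a subcomplex whose fundamental group maps onto that of $X(r)$, provided
$n-|r|\geq3$. Hence the preimage $\tX(r)$ of $X(r)$ in $\tX$ is connected whenever
$|r|\leq n-2$.

Choose $h_v\in H(v)$ for each $v$, and put $r_e=2+\#\{v:e(h_v)=e\}$. Then
$|r|=2|E|+m\leq n-2$. For a vertex $p$ of $\tX(r)$, let $p^+\in\Omega$ be obtained by pulling
along $h_v$ at every empty vertex $v$; these pulls span a cube. Every vertex of $\Omega$ has
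the form $p^+$, as one sees by pushing along all the $h_v$. Suppose $q\in\tX(r)$ is obtained
from $p\in\tX(r)$ by a push along $h\in H(v)$. This push commutes with the pulls of other
colours, so $q^+=p^+$ if $h=h_v$, and $q^+=p^+\cdot(h,h_v)$ otherwise. The result follows from
the connectedness of $\tX(r)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{rebuild}]
By Lemma~\ref{steps} and Proposition~\ref{connected}, $\theta_p=\theta$ does not depend on $p$.
The number of times a step $(h,k)$ can be repeated, starting at $p$, is $p(e(k))-2$. Applying
Lemma~\ref{steps} to $\Phi$ and $\Phi^{-1}$, we get
\[
\Psi(p)\bigl(e(\theta k)\bigr)=p(e(k))\qquad\text{for all }p\in\Omega,\ k\in H .
\]
Let $k$ and $\bar k$ be the halves of an edge. Since $\Psi$ is onto, the edges $e(\theta k)$
and $e(\theta\bar k)$ hold equally many particles at every vertex of $\Omega'$. As
$n'>2|E'|+m'$, this forces them to be the same edge. So $\theta$ is an isomorphism
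$\Gamma\to\Gamma'$ which takes the state of $p$ to the state of $\Psi(p)$. In particular
$n=n'$.

Fix $p_0\in\Omega$, and let $g_\Phi$ be the lift of $\theta$ with $g_\Phi(p_0)=\Psi(p_0)$. It
is determined by the domains $\Phi(b_h(p_0))$, $h\in H$. By Lemma~\ref{steps} and
Proposition~\ref{connected}, $g_\Phi=\Psi$ on all of $\Omega$. Thus $g_\Phi$ is the unique
element of $\cI(\tX,\tX')$ which agrees with $\Phi$ on all the domains $b_h(p)$, $p\in\Omega$.
The remaining assertions follow from this description.
\end{proof}

\section{The measure equivalence class of $P_n\Gamma$}

Let $(\Gamma,n)$ and $(\Gamma',n')$ be stable, and put $G=B_n\Gamma$ and $G'=B_{n'}\Gamma'$.
Most of this section is devoted to the proof of the following result.

\begin{theorem}\label{couplings}
Let $\Sigma$ be a coupling of finite index subgroups $G_0\leq G$ and $G_0'\leq G'$. Then
$n=n'$, $\Gamma\cong\Gamma'$, and there is a measurable map
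$\kappa\colon\Sigma\to\cI(\tX,\tX')$ with $\kappa((g,g')\omega)=g'\kappa(\omega)g^{-1}$ for all
$g\in G_0$ and $g'\in G_0'$.
\end{theorem}

The induced space $(G\times G')\times_{G_0\times G_0'}\Sigma$ is a coupling of $G$ and $G'$
containing $\Sigma$. So we may assume that $G_0=G$ and $G_0'=G'$.

\subsection{Comparing subgroups across a coupling}

We use a pointwise version of the stable containment of subgroupoids found in
\cite{Kid1,GH}. For $A\leq G$ and $A'\leq G'$, call a measurable set $U\subseteq\Sigma$
\emph{$(A,A')$-confined} if $(a,g')U\cap U=\varnothing$ for all $a\in A$ and $g'\in G'-A'$. Up
to null sets, there is a countable union of confined sets which contains every confined set.
We write $A\prec_\omega A'$ if $\omega$ lies in this union. The relation $A'\prec_\omega A$ is
defined by exchanging the roles of the two groups. Only countably many subgroups will occur, so
the assertions below hold simultaneously for almost all $\omega$.

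A \emph{field} is a measurable $G'$-equivariant map defined on a $G'$-invariant subset of
$\Sigma$. An element $g\in G$ acts on fields by $(g\xi)(\omega)=\xi(g^{-1}\omega)$.

\begin{lemma}\label{prec}
\begin{enumerate}
\item The relation $A\prec_\omega A'$ is preserved on shrinking $A$ or enlarging $A'$. If
$A\prec_\omega A_1'$ and $A\prec_\omega A_2'$, then $A\prec_\omega A_1'\cap A_2'$.
\item If $A\prec_\omega A'$, then $gAg^{-1}\prec_{(g,g')\omega}g'A'g'^{-1}$.
\item If $\xi$ is an $A$-invariant field with values in a countable $G'$-set, then
$A\prec_\omega\Stab(\xi(\omega))$.
\item If $A\prec_\omega A'\prec_\omega B$, then $A\cap B$ has finite index in $A$. In particular
$A\prec_\omega1$ is impossible for infinite $A$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1) and (2), take intersections and translates of confined sets. For (3), note that the level
sets of $\xi$ are confined. If the hypothesis of (4) holds on a set of positive measure, there is
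a set $U$ of positive measure which is both $(A,A')$-confined and $(A',B)$-confined. If $a\in A$
and $(a,g')U$ meets $U$, then $g'\in A'$, and so $a\in B$. Hence representatives of distinct cosets
of $A\cap B$ in $A$ move the image of $U$ in $\Sigma/G'$ to disjoint sets. Since $\Sigma/G'$ has
finite measure, the index is finite. For the last assertion take $B=1$; the translates of a
fundamental domain for $G$ show that $1\prec_\omega1$ always holds.
\end{proof}

Let $T$ be one of the trees $T'_w$, $w\in V'$, let $F\leq G$, and let $\Sigma_0\subseteq\Sigma$ be
an $F\times G'$-invariant set of positive measure. Vertex fields $\Sigma_0\to T$ exist, since they
can be prescribed freely on a fundamental domain for $G'$. We say that $F$ is \emph{elliptic} over
$T$ on $\Sigma_0$ if it fixes a vertex field. We say that $F$ is \emph{amenable} over $T$ on
$\Sigma_0$ if there are fields $\xi_i\colon\Sigma_0\to\Prob(T)$, with values in the probability
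measures on the vertices, such that
\[
\int_{\Sigma_0/G'}\|f\xi_i-\xi_i\|_1\longrightarrow0\qquad\text{for all }f\in F .
\]
Elliptic implies amenable. By exhaustion there is a largest invariant set (possibly null) on which
$F$ is elliptic over $T$. It is preserved by the centralizer of $F$. On its complement we call $F$
\emph{nowhere elliptic}.

\begin{lemma}\label{amenable}
If $F$ is amenable over $T'_w$ on $\Sigma_0$ for every $w\in V'$, then $F$ is an amenable group.
\end{lemma}

\begin{proof}
Product measures give almost invariant fields of probability measures on the vertices of
$\prod_wT'_w$. The group $G'$ acts freely on this set, so there is an equivariant map from it to
$G'$. We obtain almost invariant fields $\xi_i\colon\Sigma_0\to\Prob(G')$. Put
$u_i(\omega)=\xi_i(\omega)(1)$, extended by zero to $\Sigma$. By equivariance,
\[
\int_\Sigma u_i=\mu(\Sigma_0/G'),\qquad
\int_\Sigma|fu_i-u_i|=\int_{\Sigma_0/G'}\|f\xi_i-\xi_i\|_1 .
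\]
Let $Z$ be a fundamental domain for $G$. After normalization, the functions
$g\mapsto\int_{gZ}u_i$ are almost $F$-invariant probability measures on $G$. Since $F$ acts freely
on $G$, it is amenable.
\end{proof}

The next lemma is of a well known type (compare \cite{Ada,MS}). Its proof begins with the convexity
argument familiar from Popa's intertwining technique.

\begin{lemma}\label{dichotomy}
Let $F$ and $F_1$ be commuting subgroups of $G$ which preserve $\Sigma_0$. If $F_1$ is nowhere
elliptic over $T$ on $\Sigma_0$, then $F$ is amenable over $T$ on $\Sigma_0$.
\end{lemma}

\begin{proof}
Fix a vertex field $s$ on $\Sigma_0$. The kernel $e^{-d(x,y)}$ on the vertices of a tree is positive
definite. So there are an orthogonal representation $\mathcal K$ of $G'$ and an equivariant map
$\eta$ from the vertices of $T$ to $\mathcal K$, whose image spans a dense subspace, with
$\langle\eta(x),\eta(y)\rangle=e^{-d(x,y)}$.

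Suppose that $\int_{\Sigma_0/G'}e^{-d(s,gs)}\geq\delta>0$ for all $g\in F_1$. In the Hilbert space
of square integrable $\mathcal K$-valued fields, let $\zeta$ be the element of least norm in the
closed convex hull of the $F_1$-orbit of $\eta\circ s$. It is $F_1$-invariant, and it is nonzero
because $\langle\zeta,\eta\circ s\rangle\geq\delta$. Where $\zeta(\omega)\neq0$, the function
$x\mapsto|\langle\zeta(\omega),\eta(x)\rangle|$ is not identically zero and tends to zero as $x$
leaves bounded sets. So the set where it exceeds half its supremum is nonempty and bounded. Take the
circumcentre of this set, replacing the midpoint of an edge by the occupied end. This gives an
$F_1$-invariant vertex field on $\{\zeta\neq0\}$, contrary to the hypothesis.

Hence there are $g_i\in F_1$ with $d(s,g_is)\to\infty$ in measure on $\Sigma_0/G'$. Let $\xi_i$ be
the uniform probability measure on the vertices of the segment $[s,g_is]$. Fix $f\in F$, and put
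$R=d(s,fs)$. Since $f$ commutes with $g_i$, the measure $f\xi_i$ is uniform on $[fs,g_ifs]$. The ends
of this segment are at distances $R$ and $g_iR$ from those of $[s,g_is]$. Therefore
\[
\|f\xi_i-\xi_i\|_1\leq\min\left\{2,\ \frac{2\,(R+g_iR+2)}{d(s,g_is)+1}\right\}.
\]
The function $g_iR$ has the same distribution as $R$. So the right-hand side tends to zero in measure,
and, being bounded, also in $L^1$.
\end{proof}

\begin{proposition}[Frames go to frames]\label{frames}
We have $m=m'$. Let $\{D_v\}$ be a frame of $\tX$. For almost every $\omega$ and each $v$, there is a
smallest domain $D'_v$ of $\tX'$ with $A_{D_v}\prec_\omega A_{D'_v}$, and $\{D_v'\}$ is a frame.
\end{proposition}

\begin{proof}
Put $F_v=A_{D_v}$. These are commuting nonabelian free groups; let $F$ be the group they generate.
Partition $\Sigma$ into finitely many $F\times G'$-invariant sets, on each of which every $F_v$ is
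either elliptic or nowhere elliptic over each tree $T'_w$. We work on one such set $\Sigma_0$ of
positive measure.

By Lemma~\ref{amenable}, for each $v$ there is $v'\in V'$ such that $F_v$ is not amenable over
$T'_{v'}$. By Lemma~\ref{dichotomy}, every $F_u$ with $u\neq v$ is then elliptic over $T'_{v'}$. So
$v\mapsto v'$ is injective and $m\leq m'$. Frames exist on both sides, so $m=m'$ by symmetry. Hence
$v\mapsto v'$ is a bijection, and $F_v$ is elliptic over every tree except $T'_{v'}$.

By Lemmas~\ref{prec}.3 and~\ref{recognition}.1, $F_v\prec_\omega A_{D'}$ for some domain $D'$ of colour
$v'$. By Lemmas~\ref{prec}.1, \ref{prec}.4 and~\ref{groups}.1, the domains with
$F_v\prec_\omega A_{D'}$ have nontrivial groups and are closed under intersection. One of least level is
therefore the smallest; call it $D'_v(\omega)$. By Lemma~\ref{prec}.2, $D'_v$ is a field, and it is
$F$-invariant because $F$ normalizes $F_v$.

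Suppose $A_{D'_v(\omega)}$ is cyclic on a set of positive measure. There its axis is an invariant field
of lines in $T'_{v'}$. Take the uniform measure on the segment of radius $i$ in this line, centred at the
projection of a fixed vertex field. As $i\to\infty$, these measures show that $F_v$ is amenable over
$T'_{v'}$ on that set. This contradicts Lemma~\ref{amenable}. So $A_{D'_v(\omega)}$ is nonabelian.

Finally, we drop $\omega$ from the notation for the domains. By Lemmas~\ref{prec}.1 and~\ref{prec}.3,
\[
F_v\prec_\omega L_v:=A_{D'_v}\cap\bigcap_{u\neq v}\Stab(D'_u),
\]
so $L_v\neq1$. Lemma~\ref{recognition}.2 gives domains $D_v^*$ with $\prod D_v^*\subseteq\tX'$ and
$L_v\leq A_{D_v^*}$. By minimality $D'_v\subseteq D_v^*$, so $\prod D'_v\subseteq\tX'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{couplings}]
Fix a generic $\omega$. For $D\in\cD_0$, let $\Phi(D)$ be the smallest domain with
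$A_D\prec_\omega A_{\Phi(D)}$. By Proposition~\ref{frames}, $\Phi\colon\cD_0\to\cD_0'$ takes frames to
frames. Define $\Phi'\colon\cD'_0\to\cD_0$ in the same way. Lemmas~\ref{prec}.4 and~\ref{groups}.2 give
$D\subseteq\Phi'\Phi(D)$. Put $D$ in a full frame (Lemma~\ref{poset}.1). Its image under $\Phi'\Phi$ is a
frame containing it member by member. The levels cannot add up to more than $n$, so the two frames are
equal. Thus $\Phi'\Phi=\mathrm{id}$, and likewise $\Phi\Phi'=\mathrm{id}$.

For domains $D$ and $D'$ of level at least $2$, write $D\leftrightarrow D'$ if
$A_D\prec_\omega A_{D'}$ and $A_{D'}\prec_\omega A_D$. Suppose $D_i\leftrightarrow D_i'$ for $i=1,2$, and
$D_1\subseteq D_2$. Then $A_{D_1'}\prec_\omega A_{D_2}\prec_\omega A_{D_2'}$, so $D_1'\subseteq D_2'$ by
Lemmas~\ref{prec}.4 and~\ref{groups}.2. The converse is symmetric. Hence $\leftrightarrow$ is a partial
bijection which preserves inclusion in both directions. We have just seen that it extends $\Phi$.

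Let $b$ have level $2$. By Lemma~\ref{poset}, $b=D_1\cap D_2$ with $D_1,D_2\in\cD_0$. Then
$A_b\prec_\omega A_{\Phi D_1}\cap A_{\Phi D_2}$. This intersection is nontrivial, so it equals $A_{b'}$,
where $b'=\Phi D_1\cap\Phi D_2\in\cD'$. In the other direction,
$A_{b'}\prec_\omega A_{D_1}\cap A_{D_2}=A_b$. Thus $b\leftrightarrow b'$. By symmetry, $\leftrightarrow$
restricts to an isomorphism $\Phi_\omega\colon\cD\to\cD'$.

Each value $\Phi_\omega(D)$ depends measurably on $\omega$, and
$\Phi_{(g,g')\omega}=g'\Phi_\omega g^{-1}$ by Lemma~\ref{prec}.2. Theorem~\ref{rebuild} now gives $n=n'$ and
$\Gamma\cong\Gamma'$, and shows that $\kappa(\omega)=g_{\Phi_\omega}$ is measurable and equivariant.
\end{proof}

\subsection{Superrigidity}

\begin{theorem}\label{superrigid}
Let $(\Gamma,n)$ be stable. A countable group $\Lambda$ is measure equivalent to $P_n\Gamma$
(equivalently, to $B_n\Gamma$) if and only if there is a homomorphism $\Lambda\to\hG$ with finite kernel
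and image of finite index. If $(\Gamma',n')$ is also stable, then $P_n\Gamma$ and $P_{n'}\Gamma'$ are
measure equivalent if and only if $n=n'$ and $\Gamma\cong\Gamma'$.
\end{theorem}

\begin{proof}
The ``if'' assertions are clear, and the second ``only if'' is part of Theorem~\ref{couplings}. For the
first, let $G_0\leq G$ have finite index. By Theorem~\ref{couplings}, we can apply
Theorem~\ref{criterion} to $G_0\leq\hG$ once we check the condition on conjugacy classes. Suppose
$g\in\hG$ has finitely many $G_0$-conjugates. Then it centralizes a subgroup of finite index in $G$. For
each $D\in\cD$, the groups $A_D$ and $A_{gD}=gA_Dg^{-1}$ therefore share a subgroup of finite index in
both. By Lemma~\ref{groups}.2, $gD=D$. So $g$ induces the identity of $\cD$, and $g=1$ by
Theorem~\ref{rebuild}.
\end{proof}

\begin{corollary}\label{actions}
Let $(\Gamma,n)$ be stable, and let $G_0$ have finite index in $B_n\Gamma$; for instance,
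$G_0=P_n\Gamma$. Let $G_0\curvearrowright Z$ and $\Lambda\curvearrowright Z'$ be free ergodic probability
measure preserving actions, where $\Lambda$ is any countable group. If the actions are stably orbit
equivalent, or if $L^\infty(Z)\rtimes G_0\cong L^\infty(Z')\rtimes\Lambda$, then they are virtually
conjugate.
\end{corollary}

\begin{proof}
In the first case, let $\Sigma$ be the associated ergodic coupling, and take $\rho$ and $\kappa$ from
Theorem~\ref{criterion}. After translating $\kappa$ and conjugating $\rho$, we may assume that
$\Sigma_1=\kappa^{-1}(1)$ has positive measure. The translates of $\Sigma_1$ cover $\Sigma$. The elements
$(\rho(\lambda),\lambda)$ with $\lambda\in\rho^{-1}(G_0)$ preserve $\Sigma_1$, and all other elements move
it off itself. So $Z'=\Sigma/G_0$ is induced from $\rho^{-1}(G_0)\curvearrowright\Sigma_1$, and
$Z=\Sigma/\Lambda$ is induced from $\rho(\Lambda)\cap G_0\curvearrowright\Sigma_1/\ker\rho$. This is a
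virtual conjugacy.

For the second case we quote \cite{HHL}, which builds on \cite{BIP}. If a countable group acts properly on
a locally finite, finite-dimensional CAT(0) cube complex, with no finite orbit in the complex or in its
visual boundary, then for each of its free ergodic probability measure preserving actions $L^\infty(Z)$ is
the only Cartan subalgebra of the crossed product, up to unitary conjugacy. This applies to $G_0$ acting on
$\tX$. Indeed, a geodesic ray projects to a monotone path in each $T_v$, and at least one of these paths is
unbounded. So a finite orbit in the visual boundary would give a finite orbit of ends of some $T_v$. This is
impossible, because $G_0$ contains a nonabelian free group acting freely on $T_v$. The isomorphism of
crossed products can therefore be arranged to take $L^\infty(Z)$ to $L^\infty(Z')$. By Singer's theorem
\cite{Sin} the actions are then orbit equivalent, and the first case applies.
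\end{proof}

We finish by showing that the hypotheses are needed.

\begin{proposition}\label{cutpoints}
Let $\Gamma$ be a graph with a cut point, and let $n\geq2$.
\begin{enumerate}
\item If $\Gamma$ has a leaf, for instance if it is a tree, then $P_n\Gamma$ is measure equivalent to a group
which is not finitely generated.
\item If $\Gamma$ has no leaf, then $\operatorname{Out}(B_n\Gamma)$ is infinite, and some coupling of
$B_n\Gamma$ with itself has no equivariant map to $\hG$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Let $e$ join a leaf to $v\in V$. Consider the state with one particle at $v$ and the others on $e$. All
moves at this state have colour $v$, so a push onto an edge other than $e$ lies in no square of $X$. The
hexagon in which two particles exchange places at $v$ crosses this edge of $X$ exactly once. Hence
$B_n\Gamma\cong G_1*\mathbb Z$ for some group $G_1$. The groups $\mathbb Z$ and $\mathbb Q$ have orbit
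equivalent free actions \cite{OW}, and this property passes to free products \cite{Gab}. So $B_n\Gamma$ is
measure equivalent to $G_1*\mathbb Q$.

(2) Let $\Gamma_1$ be an end block of $\Gamma$, meeting the rest $\Gamma_2$ at a vertex $v$. As there are no
leaves, $\Gamma_1$ has two half-edges $h\neq k$ at $v$, and $\Gamma_2$ contains a cycle. Let $W$ be the
hyperplane of $X$ with label $h$ for which the other $n-1$ particles lie in the connected set $\Gamma_1-v$.
It is embedded and two-sided. A loop which pushes along $h$, rearranges the particles in $\Gamma_1-v$ and
pulls along $k$ crosses $W$ once. So $B_n\Gamma$ is an HNN extension over $\pi_1W$, with a stable letter $t$.
Let $z$ be a loop in which the particle at $v$ travels around a cycle of $\Gamma_2$ and returns. It misses
$W$ and commutes with $\pi_1W$, so $t\mapsto zt$ defines an automorphism. This automorphism has infinite order
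on $H_1(B_n\Gamma)$, because $z$ has nonzero image in $H_1(\Gamma)$. Thus $\operatorname{Out}(B_n\Gamma)$ is
infinite.

An automorphism $\alpha$ makes $B_n\Gamma$ into a coupling with itself, by
$(g,g')\omega=g'\omega\,\alpha(g)^{-1}$. If $\kappa$ is an equivariant map to $\hG$, then $\alpha$ is
conjugation by $\kappa(1)$. Only finitely many outer classes arise in this way.
\end{proof}

\begin{remark}
For $\Gamma=K_5$ or $K_{3,3}$, the group $P_2\Gamma$ is a closed hyperbolic surface group \cite{Abr}, and so
is measure equivalent to a free group. Hence Theorem~\ref{superrigid} needs a lower bound on $n$. Our proof
uses a frame with one member at each vertex, and so it cannot work when $n<2m$. We do not know whether the
theorem holds for all $n$ above an absolute constant.
\end{remark}

\begin{thebibliography}{99}\small

\bibitem{Abr} A.~Abrams, \emph{Configuration spaces and braid groups of graphs}, Ph.D. thesis,
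University of California, Berkeley, 2000.

\bibitem{Ada} S.~Adams, Indecomposability of equivalence relations generated by word hyperbolic groups,
\emph{Topology} 33 (1994).

\bibitem{AGH} J.~Aguilar-Guzm\'an, J.~Gonz\'alez and T.~Hoekstra-Mendoza, Farley--Sabalka's Morse-theory
model and the higher topological complexity of ordered configuration spaces on trees, \emph{Discrete
Comput. Geom.} 67 (2022).

\bibitem{AO1} B.~H.~An and S.~Oh, Quasi-isometry classification of certain graph $2$-braid groups and its
applications, arXiv:2502.10366.

\bibitem{AO2} B.~H.~An and S.~Oh, Cubical structures and the large-scale geometry of graph braid groups,
arXiv:2602.15636.

\bibitem{AOP} B.~H.~An, S.~Oh and J.~Park, Hierarchical geometry and right-angled Artin groups in graph
braid groups, arXiv:2609.06589.

\bibitem{BFS} U.~Bader, A.~Furman and R.~Sauer, Integrable measure equivalence and rigidity of hyperbolic
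lattices, \emph{Invent. Math.} 194 (2013).

\bibitem{BIP} R.~Boutonnet, A.~Ioana and J.~Peterson, Properly proximal groups and their von Neumann
algebras, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 54 (2021).

\bibitem{CS} P.-E.~Caprace and M.~Sageev, Rank rigidity for CAT(0) cube complexes, \emph{Geom. Funct. Anal.}
21 (2011).

\bibitem{CW} J.~Crisp and B.~Wiest, Embeddings of graph braid and surface groups in right-angled Artin
groups and braid groups, \emph{Algebr. Geom. Topol.} 4 (2004).

\bibitem{Far} M.~Farber, Collision free motion planning on graphs, in \emph{Algorithmic Foundations of
Robotics VI}, Springer, 2005.

\bibitem{Fur1} A.~Furman, Gromov's measure equivalence and rigidity of higher rank lattices, \emph{Ann. of
Math.} 150 (1999).

\bibitem{Fur2} A.~Furman, Orbit equivalence rigidity, \emph{Ann. of Math.} 150 (1999).

\bibitem{Gab} D.~Gaboriau, Examples of groups that are measure equivalent to the free group, \emph{Ergodic
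Theory Dynam. Systems} 25 (2005).

\bibitem{Gen} A.~Genevois, Negative curvature in graph braid groups, \emph{Internat. J. Algebra Comput.} 31
(2021).

\bibitem{GH} V.~Guirardel and C.~Horbez, Measure equivalence rigidity of $\operatorname{Out}(F_N)$,
arXiv:2103.03696.

\bibitem{HH1} C.~Horbez and J.~Huang, Measure equivalence classification of transvection-free right-angled
Artin groups, \emph{J. Mod. Dyn.} 18 (2022).

\bibitem{HH2} C.~Horbez and J.~Huang, Measure equivalence rigidity among the Higman groups, \emph{J. Eur.
Math. Soc.}

\bibitem{HHL} C.~Horbez, J.~Huang and J.~L\'ecureux, Proper proximality in non-positive curvature,
\emph{Amer. J. Math.} 145 (2023).

\bibitem{Iva} N.~V.~Ivanov, Automorphisms of complexes of curves and of Teichm\"uller spaces, \emph{Int.
Math. Res. Not.} (1997).

\bibitem{JS} K.~Jankiewicz and K.~Schreve, Products of free groups inside graph braid groups, preprint.

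\bibitem{Kid1} Y.~Kida, Measure equivalence rigidity of the mapping class group, \emph{Ann. of Math.} 171
(2010).

\bibitem{Kid2} Y.~Kida, Rigidity of amalgamated free products in measure equivalence, \emph{J. Topol.} 4
(2011).

\bibitem{Knu} B.~Knudsen, The topological complexity of pure graph braid groups is stably maximal,
\emph{Forum Math. Sigma} 10 (2022).

\bibitem{LEC} A.~Lempel, S.~Even and I.~Cederbaum, An algorithm for planarity testing of graphs, in
\emph{Theory of Graphs (Rome, 1966)}, Gordon and Breach, 1967.

\bibitem{MS} N.~Monod and Y.~Shalom, Orbit equivalence rigidity and bounded cohomology, \emph{Ann. of Math.}
164 (2006).

\bibitem{Oh} S.~Oh, Quasi-isometry invariants of weakly special square complexes, arXiv:2009.03865.

\bibitem{OW} D.~Ornstein and B.~Weiss, Ergodic theory of amenable group actions. I, \emph{Bull. Amer. Math.
Soc.} 2 (1980).

\bibitem{Sab} L.~Sabalka, On rigidity and the isomorphism problem for tree braid groups, \emph{Groups Geom.
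Dyn.} 3 (2009).

\bibitem{Sin} I.~M.~Singer, Automorphisms of finite factors, \emph{Amer. J. Math.} 77 (1955).

\bibitem{Swi} J.~\'Swi\c{a}tkowski, Estimates for homological dimension of configuration spaces of graphs,
\emph{Colloq. Math.} 89 (2001).

\end{thebibliography}

\end{document}
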